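# Optimal blow-ups and the partite Erdős–Hajnal problem for 3-graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $N$-vertex 3-graph with a fixed forbidden induced subgraph contains a complete or empty tripartite subgraph with parts of size $\Omega(\log N/\log\log N)$. This is best possible, and it proves a conjecture of Conlon, Fox and Sudakov. The main tool also gives the optimal form of Nikiforov's theorem: a large $N$-vertex graph with $\gamma N^h$ copies of an $h$-vertex graph $H$ contains a blow-up of $H$ with parts of size $\Omega_h(\log N/\log(1/\gamma))$. The best previous bound for general $H$ was $\gamma^{1/2+o(1)}\log N$.

## 1. Introduction

All logarithms are natural.

### The partite Erdős–Hajnal problem

A $k$-graph is *$H$-free* if it has no induced copy of $H$. Disjoint vertex sets $U_1,\dots,U_\ell$ are *homogeneous* if the $k$-sets meeting $k$ different $U_i$ are all edges or all non-edges.

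Every $N$-vertex 3-graph has three homogeneous sets of size $\Omega(\sqrt{\log N})$. For $H$-free 3-graphs, Conlon, Fox and Sudakov [4] improved this to $(\log N)^{1/2+\delta}$ with $\delta=1/(55|V(H)|^2)$. They conjectured the bound $(\log N)^{1-o(1)}$; see [5, Conjecture 3.16], which is the case $k=3$ of [4, Conjecture 1]. Amir, Shapira and Tyomkyn [1] showed that for some $H$ one cannot do better than $O(\log N/\log\log N)$. We prove the conjecture with a matching bound, for any number of parts.

**Theorem 1.** *For every 3-graph $H$ and every $\ell\ge3$ there is $C$ such that, for all $n\ge2$, every $H$-free 3-graph on at least $n^{Cn}$ vertices has homogeneous sets $U_1,\dots,U_\ell$ of size $n$. If the vertices are linearly ordered, we may also require $U_1<\dots<U_\ell$.*

Let $K^{(3)}_\ell(n)$ be the complete $\ell$-partite 3-graph with parts of size $n$. In the ordered setting its parts are consecutive intervals.

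**Corollary 2.** *For fixed $t\ge4$ and $\ell\ge3$, both the Ramsey number and the ordered Ramsey number of $K_t^{(3)}$ versus $K_\ell^{(3)}(n)$ are $2^{\Theta(n\log n)}$.*

The lower bound is due to Fox and He [6]. For $\ell=3$, the upper bounds of [4], of Balko and Vizer [2], and of Chen, He, Lin and Liu [3] have the form $2^{O(n^{2-\delta(t)})}$.

### Nikiforov's theorem

The blow-up $H[n]$ of a graph $H$ replaces each vertex by $n$ vertices and each edge by a $K_{n,n}$. Nikiforov [14] proved that a large $N$-vertex graph with $\gamma N^h$ copies of an $h$-vertex graph $H$ contains $H[n]$ with $n\ge c_H(\gamma)\log N$. If $H$ has an edge, random graphs show that the best constant satisfies $c_H(\gamma)=O_H(1/\log(1/\gamma))$.

For general $H$, Nikiforov's lower bound on $c_H(\gamma)$ was improved to:

- $\gamma^{1+o(1)}$ by Rödl and Schacht [15];
- $\gamma^{1-1/e(H)+o(1)}$ by Fox, Luo and Wigderson [7];
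- $\gamma^{1/2+o(1)}$ by Fox, Wigderson and Zhou [8].

Girão, Hunter and Wigderson [9] proved the logarithmic bound for triangle-free $H$ and conjectured it in general. It was open even for $H=K_3$. Mubayi [12] recently extended Nikiforov's theorem to hypergraphs, with polynomial dependence on $\gamma$.

**Theorem 3.** *For every $h\ge2$ there is $c>0$ with the following property. Let $H$ be an $h$-vertex graph and let $e^{-c\sqrt{\log N}}\le\gamma\le1/2$. Then every $N$-vertex graph with at least $\gamma N^h$ copies of $H$ contains $H[n]$, where*
$$n=\left\lfloor \frac{c\log N}{\log(1/\gamma)}\right\rfloor .$$
*In particular, $c_H(\gamma)=\Theta_H(1/\log(1/\gamma))$ as $\gamma\to0$, for every $H$ with an edge.*

The case $h=3$ of the next statement is another conjecture from [9].

**Corollary 4.** *For every $h\ge2$ there is $C$ such that, for all $q\ge2$ and all $n\ge n_0(h,q)$, the $q$-colour Ramsey number of $K_h[n]$ is at most $q^{Cn}$.*

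### Higher uniformity

The proof in [4] does not extend to $k\ge4$, where the bound valid for all $k$-graphs is $\Omega((\log N)^{1/(k-1)})$. Combining one of our lemmas with Mubayi's method gives a better exponent for $H$-free $k$-graphs.

**Theorem 5.** *For every $k\ge4$ and every $k$-graph $H$ there is $\delta>0$ such that, for large $N$, every $H$-free $k$-graph on $N$ vertices has $k$ homogeneous sets of size at least $(\log N)^{1/(k-1)+\delta}$.*

For $k\ge4$ this falls short of the exponent $1/(k-2)-o(1)$ conjectured in [4]. We also leave open whether the lower bound on $\gamma$ in Theorem 3 can be removed, as suggested in [9].

### Method

We start from the embedding scheme of Chen, He, Lin and Liu [3], which develops that of [2, 4]. One embeds a 3-graph greedily and records the constraints imposed by embedded vertices in candidate sets and pair graphs. If the embedding fails, one obtains a graph with many triangles, almost all of one colour.

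We use this idea twice. In Section 4, a failed embedding produces such a graph. In Section 3, we embed the large homogeneous structure itself into that graph, one vertex at a time, with *weighted* candidate sets and pair graphs.

Before each step we maximize a potential, as Fox, Wigderson and Zhou [8] do. The new point is that at an exact maximizer of our potential the pair marginals are hypercontractive. A moment-positivity argument, inspired by Kelley and Meka [11] and Kelley, Lovett and Meka [10], then shows that embedding one more vertex costs very little.

## 2. A lemma on hypercontractive kernels

Norms are taken on finite probability spaces. We use the following case of Hölder's inequality, valid for $a\ge2$:
$$\|f\|_{a/(a-1)}\le\|f\|_1^{1-2/a}\,\|f\|_2^{2/a}.\tag{1}$$

**Lemma 6.** *Let $m\ge1$ and $s\ge\max(m,4)$ be integers, and let $p\ge2$ be even. Put $r=ps$ and $q=r/(r-1)$. Let $X,Y_1,\dots,Y_m$ be finite probability spaces. Suppose that each kernel $K=K_j:X\times Y_j\to[0,\infty)$ satisfies:*

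*(a) $\mathbb E_xK(x,y)=1$ for all $y$, and $\mathbb E_yK(x,y)=1$ for all $x$;*

*(b) $\|K\|_r\le e^p$;*

*(c) $\mathbb E_{x,y}K(x,y)f(x)g(y)\le\|f\|_q\|g\|_q$ for all $f,g\ge0$.*

*Then $F(y_1,\dots,y_m)=\mathbb E_x\prod_jK_j(x,y_j)$ satisfies $\|F-1\|_p\le12^m/s$.*

**Proof.** Fix one kernel $K$. By (c), duality and (1), every $f\ge0$ satisfies
$$\mathbb E_y\big(\mathbb E_xK(x,y)f(x)\big)^r\le\|f\|_q^r\le(\mathbb Ef)^{r-2}\,\mathbb Ef^2.\tag{2}$$
We bound the moments of
$$\varphi(x_1,\dots,x_p)=\mathbb E_y\prod_{i=1}^p\big(K(x_i,y)-1\big).$$

*Step 1: the second moment.* Put $\Delta(y,y')=\mathbb E_x(K(x,y)-1)(K(x,y')-1)$. For each integer $a\ge0$,
$$\mathbb E\Delta^a=\mathbb E_{x_1,\dots,x_a}\Big(\mathbb E_y\prod_{i=1}^a(K(x_i,y)-1)\Big)^2\ge0.$$
In particular, $\mathbb E\Delta^p=\mathbb E\varphi^2$.

By (a), $1+\Delta(y,y')=\mathbb E_xK(x,y)K(x,y')$. Applying (2) with $f=K(\cdot,y')$ and averaging over $y'$ gives
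$$\mathbb E(1+\Delta)^r\le\mathbb EK^2\le e^{2p}.$$
Every term in the binomial expansion of the left side is nonnegative, and $\binom rp\ge s^p$. Hence
$$\mathbb E\varphi^2\le e^{2p}s^{-p}.\tag{3}$$

*Step 2: the $s$-th moment.* The kernel $\tilde K=(1+K)/2$ also satisfies (a)–(c), and hence (2). Put
$$\psi_a(y_1,\dots,y_a)=\mathbb E_x\prod_{i=1}^a\tilde K(x,y_i).$$
Then $\psi_1=1$. Also $\mathbb E\psi_a=1$, so $\mathbb E\psi_a^p\ge1$.

For $1\le a<s$, apply (2) to $\tilde K$ and $f=\prod_{i\le a}\tilde K(\cdot,y_i)$. Since $p\le r$,
$$\mathbb E_{y_{a+1}}\psi_{a+1}^p\le\psi_a^{p(1-2/r)}(\mathbb E_xf^2)^{p/r}.$$
Averaging over $y_1,\dots,y_a$ and using Hölder's inequality gives
$$\mathbb E\psi_{a+1}^p\le(\mathbb E\psi_a^p)^{1-2/r}\Big(\mathbb E(\mathbb E_xf^2)^{p/2}\Big)^{2/r}.$$
By Jensen's inequality, Hölder's inequality and $ap\le r$,
$$\mathbb E(\mathbb E_xf^2)^{p/2}\le\mathbb E\prod_{i\le a}\tilde K(x,y_i)^p\le\mathbb E\tilde K^{ap}\le e^{ap^2}.$$
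Thus $\mathbb E\psi_{a+1}^p\le e^{2ap/s}\,\mathbb E\psi_a^p$, and so $\mathbb E\psi_s^p\le e^{ps}$. Since $|K-1|\le2\tilde K$,
$$\mathbb E|\varphi|^s\le2^{ps}\,\mathbb E\prod_{i\le p,\ j\le s}\tilde K(x_i,y_j)=2^{ps}\,\mathbb E\psi_s^p\le(2e)^{ps}.\tag{4}$$

*Step 3: interpolation.* Let $u=|\varphi|/(2e)^p$. By (3) and (4), $\mathbb Eu^2\le s^{-p}$ and $\mathbb Eu^s\le1$. For $2\le b\le s$, Hölder's inequality gives
$$\mathbb Eu^b\le s^{-p(s-b)/(s-2)}\le s^{-p}\,2^{p(b-2)},$$
because $s^{1/(s-2)}\le2$. Therefore
$$\mathbb E|\varphi|^b\le\big((4e)^b/s\big)^p.\tag{5}$$

*Step 4: expansion.* Write $F=\sum_{S\subseteq[m]}F_S$, where $F_S=\mathbb E_x\prod_{j\in S}(K_j(x,y_j)-1)$. Then $F_\emptyset=1$, and $F_S=0$ if $|S|=1$. Let $\varphi_j$ be the function $\varphi$ associated with $K_j$. If $|S|=b\ge2$, then Hölder's inequality and (5) give
$$\|F_S\|_p^p=\mathbb E_{x_1,\dots,x_p}\prod_{j\in S}\varphi_j\le\big((4e)^b/s\big)^p.$$
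Summing over $S$ yields $\|F-1\|_p\le(1+4e)^m/s\le12^m/s$. ∎

## 3. Blow-ups that avoid bad triples

Let $V_1,\dots,V_h$ be disjoint finite sets, and let $V=V_1\times\dots\times V_h$. The *density* of a subset of $V$ is its size divided by $|V|$. For an $h$-partite graph $G$ on these parts, let $T(G)\subseteq V$ be its set of transversal cliques.

**Theorem 7.** *For every $h\ge2$ there is $C\ge1$ with the following property. Let $n\ge1$, $0<\gamma\le1/2$ and $L=\log(1/\gamma)$. Let $G_0$ be an $h$-partite graph whose parts satisfy $|V_i|\ge e^{CL(n+L)}$ and for which $T(G_0)$ has density at least $\gamma$.*

*Let some triples, each meeting three different parts, be declared bad, and let $B\subseteq V$ be the set of tuples containing a bad triple. Suppose that either*

*(i) there are no bad triples, or*

*(ii) $\gamma\le1/n$ and $T(G_0)\cap B$ has density at most $\gamma^C$.*

*Then there are $n$-sets $U_i\subseteq V_i$ with $U_1\times\dots\times U_h\subseteq T(G_0)\setminus B$.*

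### Parameters

Put
$$A=3\cdot12^h,\qquad s=\lceil2A(1+hn/L)\rceil,\qquad\delta=\gamma^3.$$
Set $\eta=1$ in case (i), and $\eta=\delta^{3h+1}/s^2$ otherwise. Let $p$ be the least even integer with $e^p\ge1/(\delta\eta)$. Put $r=ps$ and $q=r/(r-1)$. None of these parameters depends on $C$.

We have $L\ge\log2$, and in case (ii) also $\log n\le L$. So in both cases
$$\log(1/\eta)=O_h(L),\qquad p=O_h(L),\qquad r=O_h(n+L).$$
We can therefore choose $C=C(h)$ so large that
$$\gamma^C/\eta\le\gamma^2\qquad\text{and}\qquad|V_i|\ge ns^2\delta^{-r-2h}\quad\text{for all }i.\tag{6}$$

### The potential

All subgraphs below are spanning. For $G'\subseteq G_0$, $\lambda\in[0,1]$ and functions $f_i:V_i\to[0,\infty)$, define
$$\Psi(G',\lambda,f_1,\dots,f_h)=\frac1{|V|}\sum_{v\in T(G')}\Big(\lambda-\frac{\lambda^2}{\eta}\mathbf 1_B(v)\Big)\prod_if_i(v_i).$$
For $G\subseteq G_0$, let $\Lambda(G)$ be the maximum of $\Psi$ over all $G'\subseteq G$, all $\lambda\in[0,1]$, and all $f_i\ge0$ with $\|f_i\|_q=1$ in the uniform probability measure on $V_i$. The maximum exists by compactness and is nonnegative.

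Taking $G'=G_0$, $\lambda=1$ and $f_i=1$ gives
$$\Lambda(G_0)\ge\gamma-\gamma^2\ge\gamma^2.\tag{7}$$

For $x\in V_i$, let $G_x$ be obtained from $G$ by deleting:

- all edges at vertices outside $V_i$ that are not adjacent to $x$ in $G$;
- all edges $yz$ for which $\{x,y,z\}$ is bad.

These are the updates of the candidate sets and of the pair graphs when $x$ is embedded.

**Lemma 8.** *Let $G\subseteq G_0$ satisfy $\Lambda(G)\ge\delta$. Let $i\in[h]$, and let $U\subseteq V_i$ have size at most $n$. Then some $x\in V_i\setminus U$ is not isolated in $G$ and satisfies $\Lambda(G_x)\ge(1-A/s)\Lambda(G)$.*

**Proof.** Assume $i=1$. Let $(G',\lambda,f_1,\dots,f_h)$ attain $\tau=\Lambda(G)$. Write $T=T(G')$ and $f(v)=\prod_jf_j(v_j)$.

*Step 1: optimality of $\lambda$.* We have $\tau=\lambda\alpha-\lambda^2\beta$, where
$$\alpha=\frac1{|V|}\sum_{v\in T}f(v)\le1,\qquad\beta=\frac1{\eta|V|}\sum_{v\in T\cap B}f(v).$$
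In particular, $\lambda\ge\tau>0$. Decreasing $\lambda$ cannot increase $\Psi$, so $\alpha\ge2\lambda\beta$. Hence $\lambda^2\beta\le\tau$, which gives
$$\lambda\alpha+\lambda^2\beta\le3\tau,\qquad\beta\le1/\delta.\tag{8}$$

*Step 2: a change of measure.* Give the support of $f_j$ the probability measure $\nu_j(z)=f_j(z)^q/|V_j|$, and let $\nu=\nu_1\times\dots\times\nu_h$. For the rest of this proof, variables range over these supports, and expectations and norms refer to these measures unless stated otherwise. Define
$$M(v)=\tau^{-1}\mathbf 1_T(v)\Big(\lambda-\frac{\lambda^2}\eta\mathbf 1_B(v)\Big)f(v)^{1-q}.$$
For functions $g_j\ge0$,
$$\Psi(G',\lambda,f_1g_1,\dots,f_hg_h)=\tau\,\mathbb E\,M(v)\prod_jg_j(v_j).$$
The uniform $q$-norm of $f_jg_j$ equals $\|g_j\|_q$. Maximality and homogeneity therefore give
$$\mathbb EM=1,\qquad\mathbb E\,M(v)\prod_jg_j(v_j)\le\prod_j\|g_j\|_q.\tag{9}$$

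Since $(q-1)r=q$, we have $\|f^{1-q}\|_r\le1$. Write $M_+=\max(M,0)$. Using (8) for the first bound, we obtain
$$\|M\|_1\le3,\qquad\|M_+\|_r\le1/\delta,\qquad\|M\|_r\le1/(\delta\eta)\le e^p.\tag{10}$$

*Step 3: vertex marginals.* In (9), take $g_j=1+\varepsilon g$ for an arbitrary real function $g$, and take all other factors equal to $1$. For small $\varepsilon$ of either sign,
$$1+\varepsilon\,\mathbb E[M(v)g(v_j)]\le1+\varepsilon\,\mathbb Eg+O(\varepsilon^2).$$
It follows that
$$\mathbb E[M\mid v_j]=1.\tag{11}$$
In particular, no vertex in the support of $f_j$ is isolated in $G$.

Each $f_k$ has uniform mean at most $1$, so the definition of $M$ gives $\mathbb E[M\mid v_j]\le\tau^{-1}f_j(v_j)^{1-q}$. By (11), $f_j^{q-1}\le1/\delta$, and hence $f_j^q\le\delta^{-r}$. By (6),
$$\nu_1(U)\le n\delta^{-r}/|V_1|\le\delta^{2h}/s^2.$$
In case (i), $B$ is empty. Otherwise, by (8),
$$\nu(T\cap B)\le\delta^{-h}\eta\beta\le\delta^{2h}/s^2.$$
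Thus the exceptional set $Z=\{v:v_1\in U\}\cup(T\cap B)$ satisfies
$$\nu(Z)\le2\delta^{2h}/s^2.\tag{12}$$

*Step 4: pair marginals.* For $2\le j\le h$, put
$$K_j(x,z)=\mathbb E[M\mid v_1=x,\ v_j=z].$$
This vanishes unless $xz$ is an edge of $G'$. It is nonnegative, since otherwise deleting $xz$ from $G'$ would increase $\Psi$. Hence
$$\|K_j\|_r\le\|M_+\|_r\le1/\delta\le e^p.$$
Together with (9) and (11), this shows that $K_2,\dots,K_h$ satisfy the hypotheses of Lemma 6.

For $y=(y_2,\dots,y_h)$, put
$$W(x,y)=\prod_{j\ge2}K_j(x,y_j),\qquad F(y)=\mathbb E_xW(x,y),\qquad Q(y)=\mathbb E_xM(x,y).$$
We have $\mathbb EQ=1$. By (1) and (10), $\|Q\|_{p/(p-1)}\le\|M\|_{p/(p-1)}\le3e^2$. Lemma 6 and Hölder's inequality now give
$$\mathbb E\,QW=1+\mathbb E\,Q(F-1)\ge1-\frac{3e^2\,12^{h-1}}s\ge1-\frac{2\cdot12^h}s.\tag{13}$$

*Step 5: removing bad triples and used vertices.* Let $\chi(x,y)$ be the indicator that $x\notin U$ and that no triple $\{x,y_j,y_k\}$ is bad.

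If $Q(y)W(x,y)\ne0$, then $y$ is a clique of $G'$ and $x$ is adjacent in $G'$ to every $y_j$, so $(x,y)\in T$. If also $\chi(x,y)=0$, then $(x,y)\in Z$. Since $r\ge2h$ and $\|Q_+\|_r\le\|M_+\|_r$, Hölder's inequality and (12) give
$$\mathbb E\,QW(1-\chi)\le\mathbb E\,Q_+W\mathbf 1_Z\le\delta^{-h}\nu(Z)^{1/2}\le2/s.$$
Combining this with (13),
$$\mathbb E\,QW\chi\ge1-(2\cdot12^h+2)/s.\tag{14}$$

*Step 6: choosing $x$.* Let $\Lambda^*$ be the maximum of $\Lambda(G_x)$ over $x\in\operatorname{supp}f_1\setminus U$. This set is nonempty because $\nu_1(U)<1$.

For such an $x$, evaluate $\Psi$ at the graph $G'\cap G_x$, the same $\lambda$, and the functions
$$f_1,\quad f_2K_2(x,\cdot),\quad\dots,\quad f_hK_h(x,\cdot).$$
When $W(x,y)>0$, a tuple $(x',y)$ is a clique of $G'\cap G_x$ exactly when it lies in $T$ and $\chi(x,y)=1$. So the value of $\Psi$ is $\tau\,\mathbb E_y\,QW\chi$. By homogeneity,
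$$\tau\,\mathbb E_y\,Q(y)W(x,y)\chi(x,y)\le\Lambda^*\prod_{j\ge2}\|K_j(x,\cdot)\|_q.\tag{15}$$
This also holds for $x\in U$, where the left side is zero.

By (1) and (11), $\|K_j(x,\cdot)\|_q^r\le\mathbb E_zK_j(x,z)^2$. Hölder's inequality therefore gives
$$\mathbb E_x\prod_{j\ge2}\|K_j(x,\cdot)\|_q\le\prod_{j\ge2}\|K_j\|_2^{2/r}\le e^{2h/s}.$$
Averaging (15) over $x$ and using (14), we conclude that
$$\Lambda^*\ge\tau e^{-2h/s}\Big(1-\frac{2\cdot12^h+2}s\Big)\ge\tau\Big(1-\frac As\Big).\qquad∎$$

**Proof of Theorem 7.** Start with $G=G_0$ and all $U_i$ empty. Apply Lemma 8 $n$ times for each $i$, with $U=U_i$. Each time, add the resulting vertex $x$ to $U_i$ and replace $G$ by $G_x$.

Since $A/s\le1/2$, (7) shows that the potential always remains at least
$$\gamma^2(1-A/s)^{hn}\ge\gamma^2e^{-2Ahn/s}\ge\gamma^3=\delta.$$
Hence all $hn$ steps can be carried out.

Suppose $y$ is chosen before $z$, from a different part. Since $z$ is not isolated when it is chosen, $yz$ was an edge of the current graph when $y$ was chosen. In particular, $yz\in E(G_0)$. If $x$ was chosen from a third part before $y$, then $yz$ survived the step at $x$, so $\{x,y,z\}$ is not bad. ∎

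**Proof of Theorem 3.** Label the vertices of $H$ by $[h]$. Choose random disjoint sets $V_1,\dots,V_h$ of size $\lfloor N/h\rfloor$. For some choice, the copies of $H$ with vertex $i$ in $V_i$ for all $i$ have density at least $\gamma$.

Between $V_i$ and $V_j$, keep the original edges if $ij\in E(H)$, and put all edges otherwise. The transversal cliques of this graph are exactly the copies just counted.

If $c$ is small enough, the hypothesis on $\gamma$ forces $N$ to be large, and
$$CL(n+L)\le C(c+c^2)\log N\le\log\lfloor N/h\rfloor.$$
Theorem 7(i) now gives $H[n]$. ∎

**Proof of Corollary 4.** By [9, Section 4], there is $\xi=\xi(q,h)>0$ with the following property. Every $q$-colouring of $K_N$ with $N\ge1/\xi$ has $h$ disjoint sets of size at least $\xi N$ on which the transversal cliques of some colour have density at least $(2q)^{-\binom h2}$.

Apply Theorem 7(i), where now $L=O_h(\log q)$. For $n$ large in terms of $h$ and $q$, it suffices to take $N=q^{O_h(n)}$. ∎

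## 4. What a failed embedding gives

Call $T\subseteq V_1\times\dots\times V_\ell$ *$j$-local* if it is defined by a conjunction of conditions, each involving at most $j$ coordinates. A 2-local set is the set of transversal cliques of an $\ell$-partite graph: join $v_i$ to $v_j$ when all conditions involving no other coordinate hold.

The next lemma is a form of the embedding dichotomy of [2, 3, 4]; see also [1]. We need the error to be an arbitrarily large power of the density. To obtain this, we impose the embedding constraints one $k$-set at a time.

**Lemma 9.** *Let $\ell\ge k\ge3$, let $H$ be a $k$-graph, and let $C\ge1$. There are $w,D\ge1$ with the following property. Let $0<\rho\le1/2$, and let $\mathcal G$ be an $H$-free $k$-graph on $[N]$, where $N\ge w$.*

*Then there are intervals $V_1<\dots<V_\ell$ of size $\lfloor N/w\rfloor$, a number $\gamma\in[\rho^D,\rho]$, a $(k-1)$-local set $T\subseteq\prod_iV_i$, and a $k$-graph $\mathcal G'$ equal to $\mathcal G$ or its complement, such that:*

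- *$T$ has density at least $\gamma$;*
- *the set of tuples in $T$ that contain an edge of $\mathcal G'$ has density at most $\gamma^C$.*

**Proof.** We first find a $k$-graph $H^*$ on some set $[w]$ such that every family $S\subseteq\binom{[w]}k$ has one of the following properties.

1. $S$ contains all $k$-subsets of a set that induces $H$ in $H^*$.
2. $S$ contains no $k$-subset of some $\ell$-set $I$ on which $H^*$ is complete or empty.

If $\ell=k$, take $H^*=H$. In general we use the induced Ramsey theorem [13]: for every $k$-graph $P$ there is a $k$-graph in which every 2-colouring of the edges contains an induced copy of $P$ with monochromatic edges.

Let $H'$ be the disjoint union of $H$, a complete $k$-graph on $\ell$ vertices, and $\ell$ isolated vertices. Apply the theorem to $H'$, apply it again to the complement of the result, and take the complement. This gives $H^*$ such that every 2-colouring of all its $k$-sets contains an induced $H'$ whose edges are monochromatic and whose non-edges are monochromatic. Colour the $k$-sets by membership in $S$. If both the edges and the non-edges of this copy lie in $S$, then property 1 holds. Otherwise property 2 holds.

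Now take intervals $X_1<\dots<X_w$ of size $\lfloor N/w\rfloor$. For $S\subseteq\binom{[w]}k$, let $\Omega_S$ consist of those $v\in\prod_iX_i$ such that
$$\{v_i:i\in e\}\in E(\mathcal G)\iff e\in E(H^*)\qquad\text{for every }e\in S.$$
Put $b=2C+\ell+2$ and $\theta_j=\rho^{b^j}$. Choose a maximal family $S$ for which $\Omega_S$ has density at least $\theta_{|S|}$. One exists because the empty family qualifies. Write $\theta=\theta_{|S|}$.

Since $\Omega_S$ is nonempty and $\mathcal G$ is $H$-free, property 1 fails. Let $I$ be given by property 2. Let $\mathcal G'=\mathcal G$ if $H^*[I]$ is complete, and let $\mathcal G'$ be the complement otherwise.

By maximality, $\Omega_{S\cup\{e\}}$ has density less than $\theta^b$ for every $e\in\binom Ik$. Let $\Omega'$ be the set of tuples in $\Omega_S$ whose $I$-coordinates contain an edge of $\mathcal G'$. It is the union of these sets $\Omega_{S\cup\{e\}}$, so it has density at most $2^\ell\theta^b$.

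Choose the coordinates outside $I$ uniformly at random. Let $\alpha$ and $\beta$ be the densities of the resulting sections of $\Omega_S$ and $\Omega'$. Then
$$\mathbb E\Big[\alpha-\frac{\beta}{2^{\ell+1}\theta^{b-1}}\Big]\ge\frac\theta2.$$
Fix a choice for which the bracket is at least $\gamma:=\theta/2$, and let $T\subseteq\prod_{i\in I}X_i$ be the section of $\Omega_S$. Then $\alpha\ge\gamma$. Since $\alpha\le1$ and $\theta\le1/2$,
$$\beta\le2^{\ell+1}\theta^{b-1}\le\theta^{2C}\le\gamma^C.$$
No member of $S$ lies inside $I$, so $T$ is $(k-1)$-local. Finally, $\rho^D\le\gamma\le\rho$ with $D=2b^{\binom wk}$. ∎

**Proof of Theorem 1.** Let $C_0$ be the constant of Theorem 7 for $h=\ell$. Apply Lemma 9 with $k=3$, the constant $C_0$, and $\rho=1/n$. The resulting set $T$ is the set of transversal cliques of an $\ell$-partite graph. Declare a triple meeting three parts bad if it is an edge of $\mathcal G'$.

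Condition (ii) of Theorem 7 holds, and $L=\log(1/\gamma)\le D\log n$. The size condition holds whenever
$$\log\lfloor N/w\rfloor\ge C_0D\log n\,(n+D\log n).$$
This follows from $N\ge n^{Cn}$ for a suitable $C=C(H,\ell)$. Theorem 7 gives $n$-sets $U_1<\dots<U_\ell$ such that no edge of $\mathcal G'$ meets three of them. These sets are homogeneous. ∎

**Proof of Corollary 2.** Suppose there is no blue $K_t^{(3)}$. Apply Theorem 1 to the blue 3-graph, with $H=K_t^{(3)}$ and $\max(\ell,t)$ parts. The triples meeting three parts cannot all be blue, so they are all red. This proves the upper bound in both settings.

For the lower bound, Fox and He [6] construct, for all large $n$, a 3-graph on $n^{\Omega(n)}$ vertices whose vertex links are triangle-free and whose complement contains no $K_3^{(3)}(n)$. Such a 3-graph contains no $K_4^{(3)}$. ∎

## 5. Proof of Theorem 5

We use an entropy version of Mubayi's pattern-counting argument [12].

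Take $w,D$ from Lemma 9 with $\ell=k$ and $C=4$. Let $n$ be large, and put $m=2n$ and $\varepsilon=1/(2D)$. Apply the lemma with $\rho=m^{-\varepsilon}$, so that
$$m^{-1/2}\le\gamma\le m^{-\varepsilon}.$$
Let $T'$ be the set of tuples in $T$ that are not edges of $\mathcal G'$. Its density is at least $\gamma/2$.

From each $V_i$, sample a list of $m$ independent uniform vertices. Let $J\subseteq[m]^k$ be the set of positions whose tuple lies in $T'$, and put $\sigma=\Pr(J=[m]^k)>0$. As in [12], every $J_0\subseteq[m]^k$ satisfies
$$\Pr(J\supseteq J_0)\le\sigma^{|J_0|/m^k}.\tag{16}$$

To see this, condition on all lists except the $i$-th. The entries of that list are independent, so Hölder's inequality gives
$$\Pr(J\supseteq J_0)\le\prod_{u=1}^m\Pr(J\supseteq J_0^{i,u})^{1/m},$$
where $J_0^{i,u}$ is obtained by copying the slice of $J_0$ with $i$-th coordinate $u$ to all $m$ values of that coordinate. Repeat for $i=1,\dots,k$. This leaves $m^k$ factors, each with exponent $m^{-k}$. Of these, $|J_0|$ equal $\sigma$ and the rest equal $1$, which proves (16).

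By (16), the entropy of $J$ is at least
$$m^{-k}\,\mathbb E|J|\,\log(1/\sigma)\ge(\gamma/2)\log(1/\sigma).$$

On the other hand, $T$ is $(k-1)$-local, so $km^{k-1}$ bits determine which positions give tuples in $T$. The set $J$ is then determined by the $m^k$ indicators of membership in $T\setminus T'$. Each indicator has mean at most $\gamma^4$, and hence entropy at most $2\gamma^2$. Subadditivity of entropy gives
$$\log(1/\sigma)\le2km^{k-1}/\gamma+4\gamma m^k\le(2k+4)m^{k-\varepsilon}.$$

Put $N'=\lfloor N/w\rfloor$. The probability that some list has fewer than $n$ distinct entries is at most
$$k\binom{N'}n(n/N')^{2n}\le k(en/N')^n.$$
This is less than $\sigma$ once $\log N\ge C'n^{k-1-\varepsilon}$, for a suitable $C'=C'(H)$. Some outcome then has $J=[m]^k$ and at least $n$ distinct entries in every list, which gives $k$ homogeneous sets of size $n$. We may therefore take $n=\Omega\big((\log N)^{1/(k-1-\varepsilon)}\big)$, and the theorem follows. ∎
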